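\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{classprob}{The classification problem for the QCSP}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\QCSP}{\mathrm{QCSP}}
\newcommand{\relstr}[1]{\mathbb{#1}}
\newcommand{\pow}{\mathcal{P}}
\newcommand{\Paid}{\mathsf{Paid}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\Done}{\mathsf{Done}}
\newcommand{\Loop}{\mathsf{Loop}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\Qon}{Q_{\mathrm{on}}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[No dichotomy for the quantified CSP]{Scales, Long Derivations, and the Failure of Dichotomy for the Quantified Constraint Satisfaction Problem}
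\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every Constraint Satisfaction Problem over a finite template is in P or NP-complete, and a test for cyclic polymorphisms tells which. The corresponding classification of the Quantified Constraint Satisfaction Problem (QCSP) has been sought for over twenty years, and seven complexity classes have been found to occur. We prove that no such classification exists unless $\mathrm{P}=\mathrm{NP}$. If $\mathrm{P}\neq\mathrm{NP}$, then there are infinitely many finite templates, all on one fixed domain, whose QCSPs lie in coNP, are neither in P nor coNP-hard, and are pairwise incomparable under polynomial-time Turing reductions. Under the same assumption, tractability of a finite template is undecidable, in fact $\Sigma^0_2$-complete. The proofs are elementary.
\end{abstract}

\maketitle

\section*{Introduction}

The Constraint Satisfaction Problem over a finite relational structure $\relstr{A}$, called the \emph{template}, asks whether an existentially quantified conjunction of atoms holds in $\relstr{A}$. If $\mathrm{P}\neq\mathrm{NP}$, then NP contains problems of intermediate complexity, by a theorem of Ladner~\cite{Lad75}. Feder and Vardi~\cite{FV98} conjectured that none of them is a CSP. Bulatov, Jeavons and Krokhin~\cite{BJK05} proposed an algebraic borderline between the easy and the hard templates, and Barto and Kozik~\cite{BK12} showed that this borderline is the existence of a single cyclic polymorphism. The conjecture was proved by Bulatov~\cite{Bul17} and Zhuk~\cite{Zhu20}; see~\cite{Zhu26} for a recent proof through a universal algorithm. So only two complexities occur, and the right one can be computed from the template.

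The \emph{Quantified} CSP keeps the template and allows universal quantifiers as well. A classification of its complexity has been one of the main goals of the algebraic approach. On two-element domains each QCSP is in P or PSPACE-complete~\cite{Sch78,CKS01}. In general the complexity depends only on the surjective polymorphisms~\cite{BBCJK09}. For templates with constants, Chen conjectured a trichotomy between P, NP-complete and PSPACE-complete, governed by the sizes of generating sets of powers~\cite{Che11,Che12}.

Zhuk and Martin~\cite{ZM22} refuted this conjecture. They found QCSPs complete for coNP, DP and $\Theta_2^P$, and they classified the three-element templates with constants. Zhuk~\cite{Zhu24} then proved that every QCSP is in $\Pi_2^P$ or is PSPACE-complete, and gave a $\Pi_2^P$-complete example. This brought the list to seven classes and left open whether it is complete, or at least finite.

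We show that the list is infinite unless $\mathrm{P}=\mathrm{NP}$. More precisely, Ladner's theorem holds for QCSPs over one fixed finite domain (Corollary~\ref{cor:ladner}), and the tractable templates on that domain form a $\Sigma^0_2$-complete set (Corollary~\ref{cor:undec}). So the QCSP has neither a finite classification nor an effective criterion like the one given by cyclic polymorphisms. We know of no earlier QCSP over a finite template that was shown, under any complexity assumption, to be of intermediate complexity.

Both results follow from an unconditional one, Theorem~\ref{thm:main}. It assigns a template to every program that operates a lamp. If the lamp is eventually off, the QCSP is coNP-complete. If the lamp is eventually on, the QCSP is in P.

In these templates a sentence can express that a circuit is unsatisfiable, but it must first \emph{pay} for the inputs of the circuit by including a derivation in a fixed calculus. The price of $k$ inputs is polynomial in the first case and exponential in the second. The difficulty is to let a program control the price. A true sentence stays true when universal variables are identified, so a sentence cannot be forced to lay out a computation on distinct cells. We ask instead for a \emph{scale}, a qualitative way of weighing sets of universal variables. A scale either has exponentially many different weights, all of which have to be listed, or it has many sets of comparable weight, and these carry a correct initial part of the computation.

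Several ideas come from earlier work. Zhuk and Martin~\cite{ZM22} observed that a QCSP can be tractable because the relations that would make it hard have only exponentially long definitions. Minors of functions are a basic tool for promise CSPs~\cite{BBKO21}, where Larrauri~\cite{Lar25} encoded tilings by conditions on minors to show that solvability by several specific algorithms is undecidable. The first axiom of a scale is de Finetti's axiom of comparative probability~\cite{dF37}. The final diagonalization is that of Ladner~\cite{Lad75} and Sch\"oning~\cite{Sch82}. For CSPs over \emph{infinite} templates, the failure of dichotomy is due to Bodirsky and Grohe~\cite{BG08}.

\subsection*{Organization of the paper}
Section~\ref{sect:prelim} fixes the terminology. In Section~\ref{sect:scales} we introduce scales and bound their number of weights from below. In Section~\ref{sect:deriv} we define the calculus and estimate the length of its derivations. In Section~\ref{sect:templates} we turn the calculus into a template, prove the main theorem and derive its consequences.

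\section{Preliminaries}\label{sect:prelim}

\subsection{Notation for sets}
We write $\pow(N)$ for the set of subsets of $N$. A \emph{total preorder} $\preceq$ is a transitive relation under which any two elements, equal or not, are comparable. Its \emph{classes} are the blocks of the equivalence ``$S\preceq T$ and $T\preceq S$''. We write $S\prec T$ if $T\preceq S$ fails. Logarithms are to base $2$.

\subsection{Relational structures and QCSP}
A \emph{template} $\relstr{A}$ is a finite set $A$ together with finitely many relations on $A$. The problem $\QCSP(\relstr{A})$ is the following.

\medskip
\begin{tabular}{ll}
INPUT: & A sentence $\mathsf{Q}_1x_1\dots\mathsf{Q}_nx_n\,\psi$, where each $\mathsf{Q}_i$ is $\forall$ or $\exists$, and\\
& $\psi$ is a conjunction of atoms $R(x_{i_1},\dots,x_{i_r})$, $R$ a relation of $\relstr{A}$.\\
QUESTION: & Is the sentence true in $\relstr{A}$?
\end{tabular}
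\medskip

\noindent
We view a sentence as a game. The universal and the existential player assign values to their variables in the order of the prefix, and the existential player wins if $\psi$ holds. The sentence is true exactly when this player has a winning strategy. Restricting to sentences without $\forall$ gives $\CSP(\relstr{A})$.

Completeness refers to polynomial-time many-one reductions. The words \emph{reduces} and \emph{hard} refer to polynomial-time Turing reductions, which makes our negative statements stronger. In this sense NP-hard and coNP-hard mean the same.

\subsection{Classification theorems}
The model for a classification is the following theorem. A polymorphism $f$ is \emph{cyclic} if it is idempotent and $f(x_0,x_1,\dots,x_{q-1})=f(x_1,\dots,x_{q-1},x_0)$ for all arguments.

\begin{thm}[\cite{BJK05,BK12,Bul17,Zhu20}]
Let $\relstr{A}$ be a finite core and $q>|A|$ a prime. If $\relstr{A}$ has a cyclic polymorphism of arity $q$, then $\CSP(\relstr{A})$ is in P. Otherwise it is NP-complete.
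\end{thm}

\noindent
For the QCSP there is the following general result. We use it only in Corollary~\ref{cor:iff}.

\begin{thm}[Zhuk~\cite{Zhu24}]\label{thm:zhuk}
For every template $\relstr{A}$, the problem $\QCSP(\relstr{A})$ is in $\Pi_2^P$ or is PSPACE-complete.
\end{thm}

\begin{classprob}
Do the problems $\QCSP(\relstr{A})$ fall into finitely many classes under polynomial-time reductions? Can one decide from $\relstr{A}$ whether $\QCSP(\relstr{A})$ is in P?
\end{classprob}

\subsection{Programs with a lamp}\label{sect:lamp}
We fix a universal programming language with two extra instructions, which switch a \emph{lamp} on and off. Programs take no input, and the lamp is initially off. By Kleene's recursion theorem~\cite{Soa87}, a program may use its own text.

We also fix a deterministic Turing machine with a one-way infinite tape that interprets this language and keeps the state of the lamp in its first cell. If the program halts, the configuration stays unchanged from then on. The usual computation table of this machine provides a finite set $Q$, a subset $\Qon\subseteq Q$, and maps $\varphi_0\colon Q^2\to Q$ and $\varphi\colon Q^3\to Q$ with the following property. From a program $\pi$ one can compute a word $w_0\dots w_p$ over $Q$, ending with the blank symbol, such that the array defined for $i,j\geq 0$ by
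\begin{align*}
\tau(i,0)&=w_{\min(i,p)},\\
\tau(0,j+1)&=\varphi_0\big(\tau(0,j),\tau(1,j)\big),\\
\tau(i+1,j+1)&=\varphi\big(\tau(i,j),\tau(i+1,j),\tau(i+2,j)\big)
\end{align*}
has $\tau(0,j)\in\Qon$ exactly when the lamp is on at time $j$. We put
\[
H(j)=\big|\{i: 1\leq i\leq j,\ \tau(0,i)\in\Qon\}\big|.
\]
If the lamp is \emph{eventually off}, then $H$ is bounded. If it is \emph{eventually on}, then $j-H(j)$ is bounded.

The set $Q$ and the maps $\varphi_0,\varphi$ do not depend on $\pi$. In Sections~\ref{sect:scales} and~\ref{sect:deriv} the program $\pi$, and with it $w_0\dots w_p$, $\tau$ and $H$, is fixed.

\section{Scales}\label{sect:scales}

A scale compares the weights of subsets of a finite set, and it also measures them in units of an arbitrary nonempty subset $E$. One should read $S\sim_E T$ as ``$S$ and $T$ weigh the same number of whole units'', and $S\to_E T$ as ``$T$ weighs one whole unit more than $S$''. The definition itself mentions no numbers.

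\subsection{Scales and runs}

\begin{defi}
A \emph{prescale} on a finite set $N$ consists of a binary relation $\preceq$ on $\pow(N)$ and, for each nonempty $E\subseteq N$, two binary relations $\sim_E$, $\to_E$ on $\pow(N)$ and a map $t_E\colon\pow(N)^2\to Q$. It is a \emph{scale} if the following hold for all subsets of $N$, with $E\neq\emptyset$. We drop the index $E$.
\begin{enumerate}[(S1)]
\item The relation $\preceq$ is a total preorder, and $\emptyset\prec S$ whenever $S\neq\emptyset$. If $U$ is disjoint from $S\cup T$, then $S\preceq T$ if and only if $S\cup U\preceq T\cup U$.
\item The relation $\sim$ is an equivalence, and $S'\sim S\to T\sim T'$ implies $S'\to T'$.
\item If $S\subseteq T$ and $T\setminus S\preceq E$, then $S\sim T$ or $S\to T$.
\item If $S\subseteq T$ and $E\preceq T\setminus S$, then $S\not\sim T$.
\item Let $S\preceq U\preceq T$. If $S\sim T$ or $S\to T$, then $U\sim S$ or $U\sim T$.
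\item Let $T\to T'$. If $\emptyset\to S$, then $t(\emptyset,T')=\varphi_0\big(t(\emptyset,T),t(S,T)\big)$. If $S\to S'\to S''$, then $t(S',T')=\varphi\big(t(S,T),t(S',T),t(S'',T)\big)$.
\end{enumerate}
The \emph{classes} of the scale are the classes of $\preceq$.
\end{defi}

\noindent
By (S1), $S\varsubsetneq T$ implies $S\prec T$. We use this without further mention.

The basic example is the \emph{uniform scale}. Put $\pos_E(S)=\lfloor |S|/|E|\rfloor$ and define
\begin{align*}
S\preceq T&\iff |S|\leq |T|, & S\sim_E T&\iff \pos_E(T)=\pos_E(S),\\
t_E(S,T)&=\tau\big(\pos_E(S),\pos_E(T)\big), & S\to_E T&\iff \pos_E(T)=\pos_E(S)+1.
\end{align*}
The axioms are immediate, and there are $|N|+1$ classes.

\begin{defi}
A \emph{run of length $K$} in a scale consists of a nonempty set $E$ and sets $\emptyset=X_0\to_E X_1\to_E\dots\to_E X_K$. The \emph{resolution} of a scale on $N\neq\emptyset$ is the largest $K\leq|N|$ such that there is a run of length $K$.
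\end{defi}

\noindent
A run that starts from the right tape shows the true behaviour of the lamp.

\begin{lem}\label{lem:run}
Let $E,X_0,\dots,X_K$ be a run such that $t_E(X_i,\emptyset)=w_{\min(i,p)}$ for all $i\leq K$. Then $t_E(\emptyset,X_j)=\tau(0,j)$ for all $j\leq K$.
\end{lem}

\begin{proof}
We show by induction on $j$ that $t_E(X_i,X_j)=\tau(i,j)$ whenever $i+j\leq K$. For $j=0$ this is the assumption. The induction step is (S6) with $T=X_j$ and $T'=X_{j+1}$.
\end{proof}

\noindent
The main result of this section says that a scale without long runs has many classes.

\begin{thm}\label{thm:scale}
Consider a scale of resolution $K$ on a set with $k\geq1$ elements, and let $m=\lfloor k/(K+1)\rfloor$. The scale has at least $(K+1)\cdot\max(1,2^{m-1})$ classes.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:scale}}
List the elements so that $\{a_1\}\preceq\dots\preceq\{a_k\}$, and put $P_i=\{a_1,\dots,a_i\}$. The sets $P_0,\dots,P_k$ lie in $k+1\geq K+1$ different classes. This settles the case $m\leq1$, so we assume $m\geq2$.

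\begin{claim}\label{cl:block}
If $1\leq i\leq k-K-1$, then $P_i\prec\{a_{i+1},\dots,a_{i+K+1}\}$.
\end{claim}

\begin{proof}
We use the unit $E=\{a_i\}$. By (S3), for each $r<i$ we have $P_r\sim P_{r+1}$ or $P_r\to P_{r+1}$. Let $q$ be the number of $r<i$ with $P_r\not\sim P_{r+1}$. By (S2), the empty set followed by the corresponding sets $P_{r+1}$ is a run of length $q\leq k$. Hence $q\leq K$, and $P_0,\dots,P_i$ lie in at most $K+1$ blocks of $\sim$.

Put $Y_j=\{a_{i+1},\dots,a_{i+j}\}$ for $0\leq j\leq K+1$, and suppose that $Y_{K+1}\preceq P_i$. For each $j$ we have $P_0\preceq Y_j\preceq P_i$, so $P_r\preceq Y_j\preceq P_{r+1}$ for some $r<i$. By (S5), $Y_j\sim P_r$ or $Y_j\sim P_{r+1}$. Thus two of the $K+2$ sets $Y_j$ lie in the same block, say $Y_j\sim Y_{j'}$ with $j<j'$. But $E\preceq\{a_{i+j'}\}\preceq Y_{j'}\setminus Y_j$, which contradicts (S4).
\end{proof}

\noindent
Cut $a_1,\dots,a_{m(K+1)}$ into consecutive groups $F_1,\dots,F_m$ of size $K+1$. By Claim~\ref{cl:block},
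\[
F_1\cup\dots\cup F_{j-1}\prec F_j\qquad(2\leq j\leq m).
\]
Consider the $(K+1)2^{m-1}$ sets $P_r\cup\bigcup_{j\in J}F_j$, where $0\leq r\leq K$ and $J\subseteq\{2,\dots,m\}$. We check that they lie in different classes.

Two of them with the same $J$ are strictly nested. Now let $S$ and $T$ come from different sets $J$. Let $F_j$ be the last group with $j\geq 2$ that is contained in exactly one of them, say in $T$. Let $U$ be the union of the later groups contained in both. Then (S1) gives
\[
S\preceq F_1\cup\dots\cup F_{j-1}\cup U\prec F_j\cup U\preceq T,
\]
and the theorem is proved.\qed

\section{Derivations}\label{sect:deriv}

We now define a calculus in which arbitrary circuits can be evaluated, but only on inputs that have been paid for, with one input on credit. Paying for a set means exhibiting a scale on it and then listing all small sets of classes of that scale. The lamp determines what ``small'' means.

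\subsection{Tables and objects}
Let $B=\{0,1\}^6\times Q$, and fix two different elements $\zero,\one\in B$. A \emph{table} on a finite set $N$ is a map $f\colon\pow(N)^3\to B$. The constant table with value $\zero$ is also denoted by $\zero$. A table $f$ encodes four things:
\begin{itemize}
\item a prescale $\sigma_f$, where $S\preceq T$ is the first bit of $f(S,T,\emptyset)$ and, for $E\neq\emptyset$, the statements $S\sim_E T$, $S\to_E T$ and the value $t_E(S,T)$ are the second bit, the third bit and the last entry of $f(S,T,E)$;
\item the family $Z_f$ of all $S$ such that the fourth bit of $f(S,\emptyset,\emptyset)$ is $1$;
\item the family $V_f$ of all $S$ such that the fifth bit of $f(S,\emptyset,\emptyset)$ is $1$;
\item the set $C_f$ of all pairs $(T,E)$ such that $E\neq\emptyset$ and the sixth bit of $f(\emptyset,T,E)$ is $1$.
\end{itemize}
These four can be prescribed independently. When we define a table by prescribing them, all unused entries get a fixed default value.

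An \emph{object} is a formal expression of one of the forms
\[
\Paid(N),\qquad\Tab(N,f),\qquad\Done(N,f),\qquad\Loop(N,f),
\]
where $f$ is a table on $N$. The set $N$ is the \emph{support} of the object, and elements of supports are called \emph{names}.

Informally, $Z_f$ is the set of classes chosen so far, and $C_f$ is a counter for the choices that remain. The object $\Done(N,f)$ says that all ways of making the remaining choices have been listed. The object $\Loop(N,f)$ says that one more choice has been tried for each class that meets $V_f$.

\subsection{The rules}
The first four rules build circuits.
\begin{enumerate}[(R1)]
\item Derive $\Paid(\emptyset)$.
\item From a name $y$ and $\Paid(N)$ derive $\Tab(N\cup\{y\},\zero)$.
\item (One rule for each $\theta\colon B\times\{0,1\}^3\to B$.) From a name $y$ and $\Tab(N,f)$ with $y\in N$ derive $\Tab(N,g)$, where
\[
g(S,T,E)=\theta\big(f(S,T,E),[y\in S],[y\in T],[y\in E]\big)
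\]
and the brackets denote truth values.
\item (One rule for each $\theta\colon B^2\to B$.) From $\Tab(N,f)$ and $\Tab(N,g)$ derive $\Tab(N,h)$, where $h(S,T,E)=\theta\big(f(S,T,E),g(S,T,E)\big)$.
\end{enumerate}
The other five make payments. In them, $\preceq$, $\to_E$ and $t_E$ refer to $\sigma_f$, and $E$ ranges over the nonempty subsets of $N$.
\begin{enumerate}[(R1)]\setcounter{enumi}{4}
\item From $\Tab(N,f)$ with $C_f=\emptyset$ derive $\Done(N,f)$.
\item From $\Tab(N,f)$ with $V_f=\emptyset$ derive $\Loop(N,f)$.
\item From $\Tab(N,f)$, $\Loop(N,g)$ and $\Done(N,h)$ derive $\Loop(N,f)$, provided that
\begin{itemize}
\item $\sigma_f=\sigma_g=\sigma_h$ and $C_f=C_g=C_h$;
\item $Z_f=Z_g\subseteq Z_h$, and $S\preceq T$ for all $S,T\in Z_h\setminus Z_f$;
\item $V_f\subseteq V_g\cup Z_h$.
\end{itemize}
\item From $\Tab(N,f)$ and $\Loop(N,g)$ derive $\Done(N,f)$, provided that
\begin{itemize}
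\item $\sigma_f=\sigma_g$, $Z_f=Z_g$ and $V_g=\pow(N)$;
\item if $T\to_E T'$ and $(T,E)\in C_g$, then $(T',E)\in C_g$;
\item if $T\to_E T'$, $(T,E)\in C_f$ and $t_E(\emptyset,T')\in\Qon$, then $(T',E)\in C_g$.
\end{itemize}
\item From $\Done(N,f)$ and $\Tab(N,g_0),\dots,\Tab(N,g_p)$ derive $\Paid(N)$, provided that
\begin{itemize}
\item $\sigma_f$ is a scale, $Z_f=\emptyset$, and $C_f$ contains all pairs $(T,E)$;
\item $(\emptyset,E)\in C_{g_0}$ for all $E$;
\item if $(S,E)\in C_{g_i}$ and $S\to_E S'$, then $(S',E)\in C_{g_{\min(i+1,p)}}$;
\item if $(S,E)\in C_{g_i}$, then $t_E(S,\emptyset)=w_i$.
\end{itemize}
\end{enumerate}
There are finitely many rules, and only (R9) depends on $\pi$. Each rule is a partial function of its premises and, for (R2) and (R3), of a name. The support of its conclusion is the union of the supports of its premises, together with the name if there is one.

A \emph{derivation of length $n$} is a sequence of $n$ objects, each obtained by a rule from earlier ones. To \emph{construct} a derivation means to list, for each step, the rule, the name and the positions of the premises. The tables are not written out.

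\begin{thm}\label{thm:price}\hfill
\begin{enumerate}[\em(i)]
\item If the lamp is eventually off, then a derivation of $\Paid(N)$ can be constructed in time polynomial in $|N|$.
\item If the lamp is eventually on, then there is a constant $c$ such that every object in a derivation of length $n$ has a support of size at most $c\log n+1$.
\end{enumerate}
\end{thm}

\subsection{Short derivations}
In this subsection we prove Theorem~\ref{thm:price}(i).

\begin{lem}\label{lem:circuits}
Let $f$ be a table on $N$. Suppose that for each $b\in B$ we are given a Boolean circuit that decides whether $f(S,T,E)=b$ from the bits $[y\in S]$, $[y\in T]$, $[y\in E]$, $y\in N$. Then a derivation containing $\Tab(N,\zero)$ can be extended in polynomial time to one ending with $\Tab(N,f)$.
\end{lem}

\begin{proof}
Represent truth values by $\zero$ and $\one$. Rule (R3) produces the input bits, and (R4) produces the gates. To assemble $f$, start from $\zero$ and apply (R4) once for each $b\in B$, with the output of the circuit for $b$ as the second premise. Here $\theta(u,v)=b$ if $v=\one$, and $\theta(u,v)=u$ otherwise.
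\end{proof}

\noindent
Starting from (R1), we add the names one at a time. So it suffices to pass from $\Paid(N\setminus\{y\})$ to $\Paid(N)$ in time polynomial in $k=|N|$. Rule (R2) gives $\Tab(N,\zero)$.

Put $d=H(k)+1$, which is bounded by a constant. Let $I\subseteq\{0,\dots,k\}$, $|I|\leq\ell\leq d$ and $0\leq s\leq k+1$. Define the table $f_{I,\ell,s}$ by the uniform scale and
\[
Z=\{S:|S|\in I\},\qquad V=\{S:|S|<s\},\qquad C=\{(T,E):H(\pos_E(T))\geq\ell\}.
\]
For $i\leq p$ let $g_i$ be a table with $C_{g_i}=\{(S,E):\min(\pos_E(S),p)=i\}$ and with default values elsewhere.

There are polynomially many of these tables. Each depends only on the sizes of its three arguments and can be tabulated, as a function of these sizes, in polynomial time. By Lemma~\ref{lem:circuits} we can therefore derive all the corresponding objects of the form $\Tab$.

We derive $\Done(N,f_{I,\ell,0})$ for all $I$ with $|I|\leq\ell$, by downward induction on $\ell$. For $\ell=d$ the set $C$ is empty, because $\pos_E(T)\leq k$, and (R5) applies.

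Let $\ell<d$. Rule (R6) gives $\Loop(N,f_{I,\ell+1,0})$. For $s=0,\dots,k$, rule (R7) gives $\Loop(N,f_{I,\ell+1,s+1})$ from $\Loop(N,f_{I,\ell+1,s})$ and $\Done(N,f_{I\cup\{s\},\ell+1,0})$. Then (R8) gives $\Done(N,f_{I,\ell,0})$ from $\Loop(N,f_{I,\ell+1,k+1})$. Its last two conditions hold because $H$ is nondecreasing, and $H(j+1)=H(j)+1$ when $\tau(0,j+1)\in\Qon$.

Finally, (R9) applied to $f_{\emptyset,0,0}$ and $g_0,\dots,g_p$ gives $\Paid(N)$.\qed

\subsection{Long derivations}
The second part of Theorem~\ref{thm:price} follows from a bound that holds for every program.

\begin{thm}\label{thm:long}
If a derivation of length $n$ contains $\Paid(N)$, where $|N|=k\geq1$, then there is $K\leq k$ such that
\[
\log n\ \geq\ \frac{k}{2}\cdot\frac{H(K)+1}{K+1}.
\]
\end{thm}

\begin{proof}
The object $\Paid(N)$ was obtained by (R9) from some $\Done(N,f^*)$ and tables $g_0,\dots,g_p$. Let $\sigma=\sigma_{f^*}$, let $K$ be the resolution of this scale, and fix a run $E,X_0,\dots,X_K$.

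The conditions of (R9) give $(X_i,E)\in C_{g_{\min(i,p)}}$ by induction on $i$. Hence $t_E(X_i,\emptyset)=w_{\min(i,p)}$, and Lemma~\ref{lem:run} yields
\begin{equation}\label{eq:lamp}
t_E(\emptyset,X_j)=\tau(0,j)\qquad\text{for all }j\leq K.
\end{equation}
Say that a table $f$ on $N$ \emph{has level $\ell$} if $\sigma_f=\sigma$ and $(X_j,E)\in C_f$ for all $j\leq K$ with $H(j)\geq\ell$. Put $d=H(K)+1$.

\begin{claim}\label{cl:list}
Let $\ell\leq d$ and let $\mathcal{C}$ be a set of $\ell$ classes of $\sigma$. The derivation contains an object $\Done(N,f)$ such that $f$ has level $\ell$ and $Z_f$ meets exactly the classes in $\mathcal{C}$.
\end{claim}

\begin{proof}
For $\ell=0$ take $f^*$. Suppose that $f$ is as required for $\ell\leq H(K)$ and $\mathcal{C}$. Let $S$ be a set whose class is not in $\mathcal{C}$. We find an object for $\mathcal{C}$ enlarged by the class of $S$.

Since $(X_K,E)\in C_f$, the object $\Done(N,f)$ was not obtained by (R5). So it was obtained by (R8) from some $\Loop(N,g)$ with $\sigma_g=\sigma$, $Z_g=Z_f$ and $V_g=\pow(N)$.

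The table $g$ has level $\ell+1$. This is vacuous if $H(K)=\ell$. Otherwise let $j\leq K$ be least with $H(j)=\ell+1$. Then $j\geq1$, $H(j-1)=\ell$ and $\tau(0,j)\in\Qon$. In particular $(X_{j-1},E)\in C_f$. By~\eqref{eq:lamp} and the third condition of (R8), $(X_j,E)\in C_g$. By the second condition, $(X_{j'},E)\in C_g$ whenever $j\leq j'\leq K$.

Now follow the premises of the form $\Loop$ backwards from $\Loop(N,g)$. We pass through applications of (R7), which preserve the prescale, $C$ and $Z$, until we reach an application of (R6). The family $V$ contains $S$ at the beginning and is empty at the end. So in one of the applications of (R7), the set $S$ is in the family $V$ of the conclusion but not in that of the $\Loop$ premise. Let $\Done(N,h)$ be the last premise of this application. Then $S\in Z_h$.

We have $\sigma_h=\sigma$ and $C_h=C_g$, so $h$ has level $\ell+1$. Moreover $Z_f\subseteq Z_h$, and $Z_h\setminus Z_f$ lies within one class. It contains $S$, because $Z_f$ does not meet the class of $S$. Thus $h$ is as required.
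\end{proof}

\noindent
Different sets $\mathcal{C}$ give different objects. So $n$ is at least the number of sets of at most $d$ classes.

Put $m=\lfloor k/(K+1)\rfloor$ and $x=\max(1,2^{m-1})$. Since $d\leq K+1$, Theorem~\ref{thm:scale} provides $d$ disjoint groups of $x$ classes each. Choosing at most one class from each group shows that $n\geq(x+1)^d$. We have $x+1\geq2\sqrt{x}\geq2^{(m+1)/2}$ and $m+1>k/(K+1)$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:price}(ii)]
Let $j-H(j)\leq c_0$ for all $j$. Then $K+1\leq(c_0+1)(H(K)+1)$ for all $K$. By Theorem~\ref{thm:long}, every object $\Paid(N)$ in a derivation of length $n$ satisfies $|N|\leq2(c_0+1)\log n$.

Any other object is obtained either by (R2), from an object $\Paid(N)$ and one name, or from premises with the same support as its own. By induction, its support has at most $2(c_0+1)\log n+1$ elements.
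\end{proof}

\section{Templates for programs}\label{sect:templates}

We can now state the main theorem.

\begin{thm}\label{thm:main}
There is a finite set $A$ and a computable map that assigns to every program $\pi$ a template $\relstr{A}_\pi$ with universe $A$, such that:
\begin{enumerate}[\em(i)]
\item $\QCSP(\relstr{A}_\pi)$ is in coNP;
\item if the lamp of $\pi$ is eventually off, then $\QCSP(\relstr{A}_\pi)$ is coNP-complete, already for sentences with prefix $\forall^*\exists^*$;
\item if the lamp of $\pi$ is eventually on, then $\QCSP(\relstr{A}_\pi)$ is in P.
\end{enumerate}
\end{thm}

\noindent
The universal variables of a sentence will be names, and the existential variables will stand for objects. An object is too large to be the value of a variable. The value will be a bounded image of the object, chosen by the universal player.

\subsection{Minors}
Let $\Omega=\{0,1\}^6$. Let $Y$ be a set of names and $\alpha\colon Y\to\Omega$. For a table $f$ on $N\subseteq Y$, its \emph{minor} $f^\alpha$ is the table on $\alpha(N)$ given by
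\[
f^\alpha(S,T,E)=f\big(N\cap\alpha^{-1}(S),\,N\cap\alpha^{-1}(T),\,N\cap\alpha^{-1}(E)\big).
\]
For an object $O$, we obtain $O^\alpha$ by replacing $N$ with $\alpha(N)$ and $f$ with $f^\alpha$. It is an object whose names are elements of $\Omega$.

\begin{lem}\label{lem:local}
Consider objects and names over $Y$, and let $\alpha$ range over all maps $Y\to\Omega$.
\begin{enumerate}[\em(i)]
\item $O_1=O_2$ if and only if $O_1^\alpha=O_2^\alpha$ for all $\alpha$.
\item A rule applies to $y,O_1,\dots,O_r$ if and only if it applies to $\alpha(y),O_1^\alpha,\dots,O_r^\alpha$ for all $\alpha$. If it gives $O$ in the first case, then it gives $O^\alpha$ in the second.
\end{enumerate}
The name $y$ is omitted for rules that take none.
\end{lem}

\begin{proof}
Minors preserve the form of an object. Next, $N=N'$ if and only if $\alpha(N)=\alpha(N')$ for all $\alpha$, and $y\in N$ if and only if $\alpha(y)\in\alpha(N)$ for all $\alpha$. To see this, use the maps that send one name to one element of $\Omega$ and all other names to another.

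The remaining conditions concern tables on a common set $N$. Equality of two tables, and each proviso in (R5)--(R9), is a conjunction of statements
\begin{equation}\label{eq:local}
\text{for all }X_1,\dots,X_6\subseteq N\colon\ \chi(X_1,\dots,X_6).
\end{equation}
Here $\chi$ is a Boolean combination of statements $f(W_1,W_2,W_3)=b$ and $W_1=\emptyset$, where $f$ is one of the tables, $b\in B$, and each $W_i$ is a Boolean combination of $X_1,\dots,X_6$ inside $N$. Six sets suffice: the largest number occurs in (S6), which mentions $S,S',S'',T,T',E$.

The map $X\mapsto N\cap\alpha^{-1}(X)$ embeds the Boolean algebra $\pow(\alpha(N))$ into $\pow(N)$. So $\chi$ holds for the minors at given subsets of $\alpha(N)$ if and only if it holds for the original tables at their preimages. Hence~\eqref{eq:local} passes to all minors.

Conversely, let $X_1,\dots,X_6\subseteq N$, and put $\alpha(y)=([y\in X_1],\dots,[y\in X_6])$. Then each $X_i$ is the preimage of a subset of $\alpha(N)$. So if~\eqref{eq:local} holds for all minors, it holds for the original tables.

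The statement about conclusions is immediate from the rules. For (R3), note that $y\in N$ lies in the preimage of $S$ exactly when $\alpha(y)\in S$.
\end{proof}

\subsection{The template}
Let $\mathcal{O}$ be the finite set of all objects whose support is a subset of $\Omega$. The universe is the disjoint union
\[
A=\Omega\cup\mathcal{O}\cup\{\bot\}.
\]
It does not depend on $\pi$. The template $\relstr{A}_\pi$ has one relation $R_\rho$ for each rule $\rho$. If $\rho$ takes a name and $r$ premises, then $R_\rho$ consists of the tuples $(u,v_1,\dots,v_r,z)\in A^{r+2}$ such that
\begin{itemize}
\item $v_1,\dots,v_r,z\in\mathcal{O}\cup\{\bot\}$, and
\item if $u\in\Omega$ and no $v_i$ is $\bot$, then $\rho$ applies to $u,v_1,\dots,v_r$ and gives $z$.
\end{itemize}
If $\rho$ takes no name, we omit $u$ and the condition $u\in\Omega$. We refer to the \emph{name position}, the \emph{premise positions} and the \emph{conclusion position} of an atom. Clearly $\relstr{A}_\pi$ can be computed from $\pi$.

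\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Phi$ be an input sentence, and let $Y$ be its set of universal variables. If a universal variable occurs in a premise or conclusion position, then $\Phi$ is false, since that variable can be given a value in $\Omega$. We assume that this does not happen.

We mark some existential variables as \emph{defined}, starting with none. An atom is \emph{active} if all its premise positions hold defined variables and its name position, if there is one, holds a universal variable. As long as some active atom has an undefined variable $v$ in its conclusion position, we choose such an atom, call it the \emph{definition} of $v$, and mark $v$ as defined. The choices are arbitrary. From now on, ``defined'' and ``active'' refer to the end of this process.

For a defined variable $v$, let $N(v)\subseteq Y$ be the union of the sets $N(v')$ over the premises $v'$ of its definition, together with the variable in the name position, if any.

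For $\alpha\colon Y\to\Omega$, we compute values $\val_\alpha(v)\in\mathcal{O}$ by applying the rules of the definitions in order. The value $\val_\alpha(v)$ does not exist if the value of a premise does not exist or the rule does not apply. Its existence and its value depend only on the restriction of $\alpha$ to $N(v)$. If it exists, its support is $\alpha(N(v))$. An active atom \emph{holds under $\alpha$} if its existential variables all have values and these, together with $\alpha$, satisfy it.

\begin{claim}\label{cl:truth}
The sentence $\Phi$ is true if and only if
\begin{enumerate}[(a)]
\item every defined variable $v$ is quantified after all the variables in $N(v)$, and
\item every active atom holds under every $\alpha\colon Y\to\Omega$.
\end{enumerate}
\end{claim}

\begin{proof}
Fix a winning strategy of the existential player, and let the universal player play according to $\alpha\colon Y\to\Omega$. By induction along the definitions, for each defined $v$ the value $\val_\alpha(v)$ exists and is the value that the strategy gives to $v$. This proves (b).

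Suppose that some $y\in N(v)$ is quantified after $v$. Take a constant map $\alpha$, and let $\alpha'$ differ from it only at $y$. The strategy gives $v$ the same value in both plays. But $\val_\alpha(v)$ and $\val_{\alpha'}(v)$ have different supports. This contradiction proves (a).

Conversely, assume (a) and (b), and fix $\omega\in\Omega$. During a play, let $\alpha(y)$ be the value chosen for $y$ if this value is in $\Omega$, and $\omega$ otherwise. The existential player gives each defined $v$ the value $\val_\alpha(v)$, which exists by (b) and is known in time by (a). All other existential variables get $\bot$.

Every premise and conclusion position then holds an element of $\mathcal{O}\cup\{\bot\}$. An inactive atom is satisfied, because it has $\bot$ in a premise position or an element outside $\Omega$ in its name position. An active atom is satisfied for the latter reason or by (b).
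\end{proof}

\noindent
Condition (a) can be checked in polynomial time, and a map $\alpha$ certifies the failure of (b). This proves part (i).

\begin{claim}\label{cl:lift}
If {\rm(b)} holds, then there is a derivation with one object $O_v$ for each defined variable $v$, and the support of $O_v$ is $N(v)$.
\end{claim}

\begin{proof}
We go through the definitions in order and construct $O_v$ so that $O_v^\alpha=\val_\alpha(v)$ for all $\alpha$. By (b), for every $\alpha$ the rule defining $v$ applies to the minors of the objects already constructed for its premises. By Lemma~\ref{lem:local}(ii) it applies to these objects themselves. Its conclusion has the required minors and support.
\end{proof}

\noindent
We prove part (iii). Let $n$ be the number of variables of $\Phi$, and let $c$ be the constant from Theorem~\ref{thm:price}(ii). The algorithm computes the definitions and the sets $N(v)$, and it checks (a).

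If $|N(v)|>c\log n+1$ for some $v$, then (b) fails by Claim~\ref{cl:lift} and Theorem~\ref{thm:price}(ii), and the algorithm rejects. Otherwise, since the arities are bounded, whether a given active atom holds under $\alpha$ depends on only $O(\log n)$ values of $\alpha$. So (b) can be checked by trying polynomially many maps for each atom. By Claim~\ref{cl:truth} this decides $\Phi$.

It remains to prove part (ii). We reduce from unsatisfiability of propositional formulas. Let $\psi$ be a formula with set of variables $N=\{y_1,\dots,y_k\}$, $k\geq1$. Define a table $g$ on $N$ by $g(S,T,E)=\one$ if $\psi$ is satisfied when exactly the variables in $S$ are true, and $g(S,T,E)=\zero$ otherwise.

By Theorem~\ref{thm:price}(i), rule (R2) and Lemma~\ref{lem:circuits}, we can construct in polynomial time a derivation $O_1,\dots,O_n$ with $O_n=\Tab(N,g)$ and $O_j=\Paid(N\setminus\{y_k\})$ for some $j$. Let $\Phi$ have the prefix $\forall y_1\dots\forall y_k\,\exists v_1\dots\exists v_n$. For each step of the derivation include the atom describing that step, with $v_i$ standing for $O_i$. Add one further atom,
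\[
R_{\mathrm{(R2)}}(y_k,v_j,v_n).
\]
Take the atoms of the derivation as the definitions. Condition (a) is trivial. By Lemma~\ref{lem:local}(ii), $\val_\alpha(v_i)=O_i^\alpha$, and these atoms hold under all $\alpha$. The further atom holds under $\alpha$ exactly when $\Tab(N,g)^\alpha=\Tab(N,\zero)^\alpha$.

By Lemma~\ref{lem:local}(i) and Claim~\ref{cl:truth}, the sentence $\Phi$ is true if and only if $g=\zero$, that is, if and only if $\psi$ is unsatisfiable. The proof of Theorem~\ref{thm:main} is complete.\qed

\subsection{Consequences of Theorem~\ref{thm:main}}
A program can compute its own template and decide any given sentence over it by exhaustive search. It can therefore diagonalize against its own QCSP.

\begin{thm}\label{thm:diag}
Let $\mathcal{L}_1$ and $\mathcal{L}_2$ be finite sets of decidable problems. Suppose that no member of $\mathcal{L}_1$ is in P and no member of $\mathcal{L}_2$ is coNP-hard. Then there is a program $\pi$ such that no member of $\mathcal{L}_1$ reduces to $\QCSP(\relstr{A}_\pi)$, and $\QCSP(\relstr{A}_\pi)$ reduces to no member of $\mathcal{L}_2$.
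\end{thm}

\begin{proof}
Let $M_1,M_2,\dots$ be an effective list of all oracle machines with polynomial clocks. By the recursion theorem, there is a program $\pi$ that computes $\relstr{A}_\pi$ and then does the following for $i=1,2,\dots$.
\begin{itemize}
\item For each $L\in\mathcal{L}_1$, it switches the lamp on and searches for an input on which $M_i$ with oracle $\QCSP(\relstr{A}_\pi)$ disagrees with $L$.
\item For each $L\in\mathcal{L}_2$, it switches the lamp off and searches for an input on which $M_i$ with oracle $L$ disagrees with $\QCSP(\relstr{A}_\pi)$.
\end{itemize}
Suppose that a search of the first kind never ends. Then $L$ reduces to $\QCSP(\relstr{A}_\pi)$, and the lamp is eventually on. By Theorem~\ref{thm:main}(iii), $L$ is in P, a contradiction.

Suppose that a search of the second kind never ends. Then $\QCSP(\relstr{A}_\pi)$ reduces to $L$, and the lamp is eventually off. By Theorem~\ref{thm:main}(ii), $L$ is coNP-hard, again a contradiction.

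So every search ends, and no $M_i$ is one of the excluded reductions.
\end{proof}

\begin{cor}\label{cor:ladner}
If $\mathrm{P}\neq\mathrm{NP}$, then there are templates $\relstr{A}_1,\relstr{A}_2,\dots$ with universe $A$ such that each $\QCSP(\relstr{A}_i)$ is in coNP, is not in P and is not coNP-hard, and $\QCSP(\relstr{A}_i)$ does not reduce to $\QCSP(\relstr{A}_j)$ for any $i\neq j$.
\end{cor}

\begin{proof}
Suppose that the templates $\relstr{A}_j$ with $j<i$ have been found. Let $\mathcal{L}_1$ consist of their QCSPs and propositional unsatisfiability. Let $\mathcal{L}_2$ consist of their QCSPs and one problem in P. Theorem~\ref{thm:diag} provides $\relstr{A}_i$, and its QCSP is in coNP by Theorem~\ref{thm:main}(i).
\end{proof}

\noindent
The assumption cannot be weakened, so the first question of the classification problem has an exact answer.

\begin{cor}\label{cor:iff}
The problems $\QCSP(\relstr{A})$, over all finite templates $\relstr{A}$, fall into finitely many classes under polynomial-time Turing reductions if and only if $\mathrm{P}=\mathrm{NP}$.
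\end{cor}

\begin{proof}
If $\mathrm{P}=\mathrm{NP}$, then $\Pi_2^P=\mathrm{P}$, and Theorem~\ref{thm:zhuk} leaves at most two classes. The converse is Corollary~\ref{cor:ladner}.
\end{proof}

\noindent
The second question has a negative answer as well.

\begin{cor}\label{cor:undec}
If $\mathrm{P}\neq\mathrm{NP}$, then the set of templates $\relstr{A}$ with universe $A$ such that $\QCSP(\relstr{A})$ is in P is $\Sigma^0_2$-complete. Moreover, no algorithm separates these templates from the templates with universe $A$ whose QCSP is coNP-complete.
\end{cor}

\begin{proof}
A template is in the set exactly when \emph{some} polynomially clocked machine is correct on \emph{all} sentences. Correctness on one sentence is decidable, so the set is in $\Sigma^0_2$.

For hardness we reduce from the question whether a given recursively enumerable set $W$ is finite, which is $\Sigma^0_2$-complete~\cite{Soa87}. The following program $\pi$ can be computed from an index of $W$. It switches the lamp on and enumerates $W$. When the $i$-th element appears, it switches the lamp off and searches for a sentence on which the $i$-th clocked machine disagrees with $\QCSP(\relstr{A}_\pi)$. It then switches the lamp on and resumes the enumeration.

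Each search ends, since otherwise a coNP-complete problem would be in P. If $W$ is finite, then the lamp is eventually on and $\QCSP(\relstr{A}_\pi)$ is in P. If $W$ is infinite, then every clocked machine is wrong on some sentence.

For the last statement, take the program that simulates a given Turing machine and switches the lamp on if the machine halts. Its QCSP is in P if the machine halts, and coNP-complete if it does not.
\end{proof}

\noindent
A $\Sigma^0_2$-complete set is not recursively enumerable, and neither is its complement. So if $\mathrm{P}\neq\mathrm{NP}$, tractability of the QCSP cannot be characterized by the existence of polymorphisms (surjective or not) satisfying one of an effectively given list of finite systems of identities. Nor can it be characterized by the existence of such polymorphisms for all systems on such a list.

\subsection{Templates with constants}
The set $A$ is very large, and we have not tried to make it small. The templates $\relstr{A}_\pi$ also lack most of the singleton unary relations, and the proof depends on this: a variable fixed to the value $\Paid(\Omega)$ would hide all supports from the universal player. We leave open whether Corollaries~\ref{cor:ladner} and~\ref{cor:undec} hold for templates that contain all constants.

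\end{document}
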